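\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HD}{\mathcal{D}}
\newcommand{\HE}{\mathcal{E}}
\newcommand{\HG}{\mathcal{G}}
\newcommand{\intO}{\int_\Omega}
\DeclareMathOperator{\re}{Re}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Sub-Bergman spaces and convexity of kernels]{Sub-Bergman Hilbert spaces and the convexity of Bergman kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_\lambda$ be the Bergman kernel of a pseudoconvex domain in $\C^n$ with weight $e^{-\lambda}$, where $\lambda$ is plurisubharmonic. We prove that
$$K_\lambda-K_{\lambda+u}-K_{\lambda+v}+K_{\lambda+u+v}$$
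is positive definite for all negative plurisubharmonic $u$ and $v$, and that $K_{\lambda+su}$ is a convex function of $s\ge0$ in the order of kernels. The optimal Ohsawa-Takegoshi theorem and the strong openness theorem are short consequences.

We also prove that $K_\lambda$ remains positive definite after multiplication by any {\it two} factors $I-\Phi(z)\Phi(w)^*$ with contractive holomorphic symbols, scalar or operator-valued. This carries the theory of sub-Bergman spaces from the unit disk to every pseudoconvex domain. Bounded holomorphic functions are multipliers of these spaces, the two defect operators of a scalar symbol have the same range, and on bounded domains a complete Nevanlinna-Pick kernel occurs only for conformal maps onto the disk minus a polar set. The number two cannot be increased, and the hypotheses on the domain and the weight cannot be dropped.
\end{abstract}

\maketitle

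\section{Introduction}

Every contraction $T$ between Hilbert spaces gives rise to a Hilbert space $H(T)$, namely, the range of the defect operator $(I-TT^*)^{1/2}$ with the range norm. If $T=T_\varphi$ is multiplication by $\varphi$ on a space with reproducing kernel $K$, we write $H(\varphi)=H(T_\varphi)$ and $H(\overline\varphi)=H(T_\varphi^*)$. The kernel of $H(\varphi)$ is then
$$\bigl(1-\varphi(z)\overline{\varphi(w)}\bigr)K(z,w).$$

For the Hardy space of the unit disk $\D$ this produces the de Branges-Rovnyak spaces; see \cite{Sa94}. For the Bergman space of $\D$ it produces the sub-Bergman spaces of Zhu \cite{Zhu96, Zhu03}, which behave quite differently. Every bounded analytic function is a multiplier of every sub-Bergman space \cite{Zhu96}, and $H(\varphi)$ always equals $H(\overline\varphi)$; see \cite{Su06, Chu18}. Luo and Zhu \cite{LZ} determined when $H(\varphi)$ has a complete Nevanlinna-Pick (CNP) kernel and when the defect operators are compact, and they found the ranges of these operators and of their squares in the compact case. More recent work on the disk includes \cite{LS, KMS}. Sub-Bergman spaces in several variables appear in \cite{Sy10, AD}.

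Much of the theory on the disk depends on the fact that the Bergman kernel is the square of the Szeg\H{o} kernel. Each of the two Szeg\H{o} kernels absorbs one factor $1-\varphi(z)\overline{\varphi(w)}$. This identity fails on multiply connected domains \cite{He72}, on the unit ball $\B_n$ with $n\ge2$, and for general weights. The purpose of this paper is to show that its consequence survives in all these cases, because of a convexity property shared by all Bergman kernels with plurisubharmonic weights.

Let $\Omega\subset\C^n$ be a pseudoconvex domain, let $\lambda$ be plurisubharmonic on $\Omega$, and let $K_\lambda$ be the Bergman kernel for the weight $e^{-\lambda}$. No regularity is assumed. We write $K\preceq L$ if the kernel $L-K$ is positive definite. Our first main result (Theorem~\ref{convex}) states that
\begin{equation}\label{eq1}
K_{\lambda+u}+K_{\lambda+v}\preceq K_\lambda+K_{\lambda+u+v}
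\end{equation}
and
\begin{equation}\label{eq2}
K_{\lambda+su}\preceq(1-s)K_\lambda+sK_{\lambda+u},\qquad 0<s<1,
\end{equation}
for all plurisubharmonic functions $u,v\le0$. The strength of these inequalities can be seen from the fact that (\ref{eq2}) alone implies, in a few lines each, the Ohsawa-Takegoshi extension theorem with the optimal constant \cite{Bl13, GZ15a} and the strong openness theorem \cite{GZ15b}.

With $u=\log|\varphi|^2$ and $v=\log|\psi|^2$, inequality (\ref{eq1}) becomes
\begin{equation}\label{eq3}
\bigl(1-\varphi(z)\overline{\varphi(w)}\bigr)\bigl(1-\psi(z)\overline{\psi(w)}\bigr)K_\lambda(z,w)\succeq0
\end{equation}
for all holomorphic $\varphi,\psi:\Omega\to\D$. Our second main result (Theorem~\ref{two}) is (\ref{eq3}) for operator-valued symbols. The case $\varphi=\psi$ is a Schwarz-Pick lemma for Bergman kernels: the quotient of $K_\lambda$ by the pullback of the Bergman kernel of $\D$ is always positive definite. With one factor in place of two, (\ref{eq3}) is classical and holds for all domains and weights; see \cite{BB84}. With two factors it appears to be new even for the unweighted ball, and for general subharmonic weights on the disk.

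These results allow us to answer the following questions, which were studied on the disk in the papers cited above.
\begin{itemize}
\item[(a)] Which functions are multipliers of a sub-Bergman space? We show that every holomorphic $\psi:\Omega\to\D$ is a contractive multiplier of every sub-Bergman space. Moreover, every $T_\varphi$ is a compression of a vector-valued Bergman shift to a co-invariant subspace.
\item[(b)] For which symbols is the kernel of $H(\varphi)$ a CNP kernel? For bounded $\Omega$ this happens exactly when $n=1$, $\varphi$ is a conformal map onto $\D$ minus a polar set, and $\lambda=\log|g|^2$ for a zero-free holomorphic function $g$.
\item[(c)] What are the ranges of the defect operators and of their squares? We identify them for every $\varphi$ and show that they are the same for $T_\varphi$ and $T_\varphi^*$. For a map $(\varphi_l)$ of $\Omega$ into a ball we prove
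$$I-\sum_l T_{\varphi_l}T_{\varphi_l}^*\le(n+1)\Bigl(I-\sum_l T_{\varphi_l}^*T_{\varphi_l}\Bigr),$$
where the constant is best possible.
\end{itemize}

Both main results come from one inequality for Toeplitz operators, Theorem~\ref{toeplitz}. Its proof starts from the argument that Berndtsson \cite{Be09} used for the Nakano positivity of direct image bundles. The closest earlier work that we know of is that of Berndtsson and Lempert \cite{BL16}, Guan \cite{Gu19}, and Nguyen and Wang \cite{NW}. There, extension and openness are deduced from the logarithmic convexity or the concavity of certain norms along a one-parameter family of sublevel sets or truncated weights. In contrast, (\ref{eq1}) and (\ref{eq2}) are linear in the kernels, and (\ref{eq1}) involves two independent directions.

\section{Weighted Bergman spaces}

Throughout the paper $\Omega$ is a pseudoconvex domain in $\C^n$ and $\lambda$ is a plurisubharmonic function on $\Omega$. The constant $-\infty$ is not counted as plurisubharmonic. We let $dV$ be Lebesgue measure and put
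$$dV_\lambda=e^{-\lambda}\,dV,\qquad L^2(\lambda)=L^2(\Omega,dV_\lambda).$$
The holomorphic functions in $L^2(\lambda)$ form the Bergman space $A^2(\lambda)$. Since $\lambda$ is locally bounded above, this is a closed subspace with a reproducing kernel $K_\lambda$. The standard weighted Bergman spaces $A^2_\alpha$ of the disk and the ball correspond to $\lambda=-\alpha\log(1-|z|^2)$, which is plurisubharmonic precisely when $\alpha\ge0$. The space $A^2(\D)$ is always taken with normalized area measure, so its kernel is $(1-z\overline w)^{-2}$.

We write $\langle\,\cdot\,,\cdot\,\rangle$ and $\|\cdot\|=\|\cdot\|_\lambda$ for the inner product and the norm of $L^2(\lambda)\otimes\C^m$, and $(\,\cdot\,,\cdot\,)$ and $|\cdot|$ for those of $\C^m$ or $l^2$. Let $P$ be the orthogonal projection onto $A^2(\lambda)\otimes\C^m$. A bounded $m\times m$ matrix function $h$ defines the Toeplitz operator $T_hf=P(hf)$ on this space. If $F$ is bounded and holomorphic, then
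\begin{equation}\label{eq4}
T_F^*\bigl[K_\lambda(\cdot,w)\,e\bigr]=K_\lambda(\cdot,w)\,F(w)^*e,\qquad w\in\Omega,\ e\in\C^m.
\end{equation}

We will use the following standard facts about the space $\mathcal H(K)$ with kernel $K$; see \cite{PR16}. The relation $K\preceq L$ holds if and only if $\mathcal H(K)$ is contractively contained in $\mathcal H(L)$. The squared norm of $f$ in $\mathcal H(K+L)$ is the minimum of $\|f_0\|^2_{\mathcal H(K)}+\|f_1\|^2_{\mathcal H(L)}$ over all decompositions $f=f_0+f_1$. Products of positive definite kernels are positive definite. Finally, $\psi$ is a contractive multiplier of $\mathcal H(K)$ if and only if $(1-\psi(z)\overline{\psi(w)})K(z,w)\succeq0$.

The next lemma is the well-known Ramadanov theorem with weights.

\begin{lemma}\label{approx}
Let $\Omega_1\subset\Omega_2\subset\cdots$ be domains with union $\Omega$, and let $\lambda_j$ be plurisubharmonic on $\Omega_j$. If $\lambda_j$ decreases pointwise to $\lambda$, then the Bergman kernels of $\Omega_j$ with weights $e^{-\lambda_j}$ converge pointwise to $K_\lambda$.
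\end{lemma}

\begin{proof}
Fix a finite linear combination $\ell$ of point evaluations. Let $N$ be its norm on $A^2(\lambda)$ and, for large $j$, let $N_j$ be its norm on the $j$th Bergman space. By polarization it is enough to show that $N_j\to N$. Restriction maps are contractive, so $N_j\ge N_{j+1}\ge N$. Choose $f_j$ in the unit ball of the $j$th space with $\ell(f_j)=N_j$. A subsequence converges locally uniformly to a holomorphic function $f$ on $\Omega$, and $\|f\|\le1$ by Fatou's lemma. Hence $\lim N_j=\ell(f)\le N$.
\end{proof}

Now let $h$ be a smooth positive definite $m\times m$ matrix function on $\Omega$ such that $h$ and $h^{-1}$ are bounded. Then $\|\sigma\|_h^2=\langle h\sigma,\sigma\rangle$ defines an equivalent norm on $L^2(\lambda)\otimes\C^m$. Let $P_h$ be the orthogonal projection onto $A^2(\lambda)\otimes\C^m$ for this norm. Since $P[h(\sigma-P_h\sigma)]=0$, we have $T_hP_h\sigma=P(h\sigma)$, and therefore
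\begin{equation}\label{eq5}
\|P_h\sigma\|_h^2=\bigl\langle T_h^{-1}P(h\sigma),P(h\sigma)\bigr\rangle.
\end{equation}
On functions, the subscripts $j$ and $\overline k$ will denote the derivatives $\partial/\partial z_j$ and $\partial/\partial\overline z_k$. The Nakano curvature form of $h$ is
$$\Theta_h(\xi)=\Bigl|h^{-1/2}\sum_jh_j\xi_j\Bigr|^2-\sum_{j,k}(h_{j\overline k}\,\xi_j,\xi_k),$$
where $\xi=(\xi_1,\dots,\xi_n)$ is an $n$-tuple of vectors in $\C^m$.

The only deep result that we need is the following estimate of H\"{o}rmander \cite{Ho65}, in the vector-valued form due to Demailly \cite[Th\'{e}or\`{e}mes 4.1 and 5.1]{De82}.

\begin{lemma}\label{hormander}
Let $h$ be as above with $\Theta_h\ge0$, and let $\sigma\in L^2(\lambda)\otimes\C^m$ be smooth. Suppose that $q\ge0$ is a measurable function such that
$$\Bigl|\sum_j(h\sigma_{\overline j},\xi_j)\Bigr|^2\le q\,\Theta_h(\xi)$$
at every point of $\Omega$ and for every $\xi$. Then
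$$\|\sigma-P_h\sigma\|_h^2\le\intO q\,dV_\lambda.$$
\end{lemma}

This is the $L^2$ estimate for the minimal solution of $\overline\partial\tau=\overline\partial\sigma$ in the trivial bundle with metric $he^{-\lambda}$, with the non-negative curvature of $\lambda$ discarded. As usual, the case of a singular $\lambda$ follows from the smooth case by regularization and the normal family argument of Lemma~\ref{approx}.

\section{An inequality for Toeplitz operators}

In this section we prove the operator inequality on which our main results rest. It concerns the following class of symbols.

\begin{definition}\label{adm}
A bounded smooth function $X$ on $\Omega$ with values in the positive semidefinite matrices is called admissible if
$$\sum_{j,k}(X_{j\overline k}\,\xi_j,\xi_k)\le0$$
at every point and for every $\xi$.
\end{definition}

Two examples will be important. A bounded smooth scalar function $y\ge0$ is admissible if $-y$ is plurisubharmonic. If $F$ is a bounded holomorphic matrix function with $F+F^*\ge0$, then $F+F^*$ is admissible.

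\begin{theorem}\label{toeplitz}
If $X$ and $Y$ are admissible, then
$$T_{X\otimes Y}\le T_{X\otimes I}\,T_{I\otimes Y}+T_{I\otimes Y}\,T_{X\otimes I}.$$
\end{theorem}

\begin{proof}
We may assume that $A^2(\lambda)\ne\{0\}$. Adding $\varepsilon I$ to both symbols and letting $\varepsilon\to0$ at the end, we may also assume that $X^{-1}$ and $Y^{-1}$ are bounded. We write $X$ for $X\otimes I$ and $Y$ for $I\otimes Y$. Thus $X$ and its derivatives commute with $Y$ and its derivatives. Put
$$h=XY,\qquad R=X^{-1}Y,\qquad J=T_XT_Y+T_YT_X.$$
The matrices $h$ and $R$ are positive definite, and we must show that $T_h\le J$.

We first compute the curvature of $h$. Given $\xi$, let $a=\sum_jX_j\xi_j$ and $b=\sum_jY_j\xi_j$. Then $\sum_jh_j\xi_j=Ya+Xb$, so
$$\Bigl|h^{-1/2}\sum_jh_j\xi_j\Bigr|^2=(Ra,a)+(R^{-1}b,b)+2\re(a,b).$$
Since $(X_{\overline k})^*=X_k$ and $(Y_{\overline k})^*=Y_k$, we also have
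$$\sum_{j,k}(h_{j\overline k}\,\xi_j,\xi_k)=2\re(a,b)+\sum_{j,k}\bigl((X_{j\overline k}Y+XY_{j\overline k})\xi_j,\xi_k\bigr).$$
The last sum is non-positive, because the symbols are admissible and tensor products of positive matrices are positive. It follows that
\begin{equation}\label{eq6}
\Theta_h(\xi)\ge(Ra,a)+(R^{-1}b,b)\ge0.
\end{equation}

Next let $f$ and $g$ belong to the vector-valued Bergman space, and set
$$\sigma=X^{-1}f+Y^{-1}g,\qquad q=(Rf,f)+(R^{-1}g,g).$$
Since $f$ and $g$ are holomorphic, $h\sigma_{\overline j}=-X_{\overline j}Rf-Y_{\overline j}R^{-1}g$, and so
$$\sum_j(h\sigma_{\overline j},\xi_j)=-(Rf,a)-(R^{-1}g,b).$$
By (\ref{eq6}) and the Cauchy-Schwarz inequality, the hypothesis of Lemma~\ref{hormander} is satisfied. On the other hand, $(h\sigma,\sigma)=q+2\re(f,g)$ pointwise. Therefore,
$$\|P_h\sigma\|_h^2=\|\sigma\|_h^2-\|\sigma-P_h\sigma\|_h^2\ge2\re\langle f,g\rangle.$$
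As $P(h\sigma)=T_Yf+T_Xg$, formula (\ref{eq5}) turns this into
\begin{equation}\label{eq7}
\bigl\langle T_h^{-1}(T_Yf+T_Xg),\,T_Yf+T_Xg\bigr\rangle\ge2\re\langle f,g\rangle.
\end{equation}

Now choose $f=T_Xp$ and $g=T_Yp$, where $p$ is an arbitrary element of the Bergman space. Then $T_Yf+T_Xg=Jp$ and $2\re\langle f,g\rangle=\langle Jp,p\rangle$. So (\ref{eq7}) says that $JT_h^{-1}J\ge J$. In other words, the self-adjoint operator
$$Z=T_h^{-1/2}JT_h^{-1/2}$$
satisfies $Z^2\ge Z$, and its spectrum does not meet the interval $(0,1)$.

It remains to rule out spectrum in $(-\infty,0]$. For $0\le t\le1$ let $Z(t)$ be the operator obtained when $X$ is replaced by $(1-t)I+tX$. These symbols are admissible and uniformly bounded below. Thus $Z(t)$ is norm continuous in $t$, and the minimum of its spectrum is a continuous function of $t$ that takes no value in $(0,1)$. Since $Z(0)=2I$, this minimum is at least $1$ for all $t$. In particular $Z=Z(1)\ge I$, which means that $J\ge T_h$.
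\end{proof}

Inequality (\ref{eq7}) is what Berndtsson's curvature theorem \cite{Be09} asserts for the family of weights $(X-sI)\otimes(Y-tI)$ at $s=t=0$, and our proof of it follows his. The new step is the passage from (\ref{eq7}) to the linear inequality $T_h\le J$.

For an admissible scalar function $y$ we obtain
\begin{equation}\label{eq8}
T_y^2\le T_{y^2}\le2T_y^2,
\end{equation}
where the first inequality merely says that $\|P(yf)\|\le\|yf\|$. This is a complex analogue of the inequality $\int y^2\,d\mu\le2(\int y\,d\mu)^2$ for a concave function $y\ge0$ and a log-concave probability measure $\mu$, which goes back to Berwald and Borell; see \cite{Bo73}.

\section{Convexity of Bergman kernels}

If $u\le0$, then $K_{\lambda+u}\preceq K_\lambda$ for trivial reasons. Our first main result is that second differences also have a sign.

\begin{theorem}\label{convex}
Suppose $u$ and $v$ are plurisubharmonic on $\Omega$ with $u\le0$ and $v\le0$. Then
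$$K_{\lambda+u}+K_{\lambda+v}\preceq K_\lambda+K_{\lambda+u+v},$$
and for $0<s<1$,
$$K_{\lambda+su}\preceq(1-s)K_\lambda+sK_{\lambda+u}.$$
\end{theorem}

\begin{proof}
First assume that $u$ and $v$ are smooth and bounded, so that $x=-u$ and $y=-v$ are admissible. Fix finitely many points $w_i\in\Omega$ and scalars $c_i$, and define
$$N(s,t)=\sum_{i,k}c_i\overline c_k\,K_{\lambda+su+tv}(w_k,w_i),\qquad s,t\ge0.$$
The space $A^2(\lambda+su+tv)$ is $A^2(\lambda)$ with the inner product $\langle Gf,g\rangle$, where $G=G(s,t)$ is the invertible Toeplitz operator with symbol $e^{sx+ty}$. Its kernel at $w$ is thus $G^{-1}K_\lambda(\cdot,w)$, and
$$N(s,t)=\bigl\langle G(s,t)^{-1}p,p\bigr\rangle,\qquad p=\sum_ic_iK_\lambda(\cdot,w_i).$$
In particular, $N$ is smooth. At the origin we have
$$G=I,\qquad\partial_sG=T_x,\qquad\partial_tG=T_y,\qquad\partial_s\partial_tG=T_{xy}.$$
Differentiating $G^{-1}$ twice and using Theorem~\ref{toeplitz}, we obtain
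$$\partial_s\partial_tN(0,0)=\bigl\langle(T_xT_y+T_yT_x-T_{xy})p,p\bigr\rangle\ge0.$$
The same argument applies with the plurisubharmonic function $\lambda+su+tv$ in place of $\lambda$. Hence $\partial_s\partial_tN\ge0$ for all $s,t\ge0$. Integration over the unit square gives
$$N(1,0)+N(0,1)\le N(0,0)+N(1,1),$$
which is the first inequality. If $v=u$, then $N(s,t)=N(s+t,0)$. So $N(s,0)$ is convex in $s$, which gives the second.

In general, exhaust $\Omega$ by an increasing sequence of relatively compact pseudoconvex domains $\Omega_j$. Convolution produces smooth plurisubharmonic functions $u^{(j)},v^{(j)}\le0$ near $\overline\Omega_j$ that decrease to $u$ and $v$. Both inequalities hold on $\Omega_j$ for these functions, and Lemma~\ref{approx} allows us to pass to the limit in each term.
\end{proof}

By the description of the space that belongs to a sum of kernels, Theorem~\ref{convex} can be restated as follows.

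\begin{cor}\label{split}
Let $u$ and $v$ be as in Theorem~\ref{convex}.
\begin{itemize}
\item[(a)] If $f\in A^2(\lambda+u)$ and $g\in A^2(\lambda+v)$, then $f+g=f_0+f_1$ for some holomorphic functions $f_0$ and $f_1$ with
$$\|f_0\|^2_\lambda+\|f_1\|^2_{\lambda+u+v}\le\|f\|^2_{\lambda+u}+\|g\|^2_{\lambda+v}.$$
\item[(b)] If $0<s<1$ and $f\in A^2(\lambda+su)$, then $f=f_0+f_1$ for some holomorphic functions $f_0$ and $f_1$ with
$$\frac1{1-s}\,\|f_0\|^2_\lambda+\frac1s\,\|f_1\|^2_{\lambda+u}\le\|f\|^2_{\lambda+su}.$$
\end{itemize}
\end{cor}

If $f_0$ and $f_1$ were only required to be measurable, these statements would reduce to the inequalities $(1-e^u)(1-e^v)\ge0$ and $e^{su}\le1-s+se^u$. The point is that nothing is lost by requiring them to be holomorphic.

We now show how part (b) contains the two known theorems mentioned in the Introduction. These remarks will not be used later.

{\it Optimal extension} \cite{Bl13, GZ15a}. Suppose $\Omega\subset\C^{n-1}\times\D$, and let $g$ be holomorphic on $\Omega'=\Omega\cap\{z_n=0\}$ with
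$$M=\int_{\Omega'}|g|^2e^{-\lambda}\,dV'<\infty,$$
where $dV'$ is Lebesgue measure on $\C^{n-1}$. Let $f$ be any holomorphic extension of $g$ to $\Omega$. Take a relatively compact pseudoconvex domain $U\subset\Omega$ and a smooth plurisubharmonic function $\mu\ge\lambda$ near $\overline U$. Apply (b) on $U$, with the weight $\mu$ and with $u=\log|z_n|^2$. The function $f_1$ must vanish where $z_n=0$, so $f_0=g$ on $U\cap\Omega'$, and
$$\int_U|f_0|^2e^{-\mu}\,dV\le(1-s)\int_U|f|^2|z_n|^{-2s}e^{-\mu}\,dV.$$
As $s\to1$, the upper limit of the right-hand side is at most $\pi M$. Letting $s\to1$, and then $U\uparrow\Omega$ and $\mu\downarrow\lambda$, we obtain by normal families an extension of $g$ whose squared norm in $A^2(\lambda)$ is at most $\pi M$.

{\it Strong openness} \cite{GZ15b}. Suppose $u\le0$ is plurisubharmonic on a ball centered at $0$, and let $f\in A^2(u)$. For $p>1$ apply (b) with $\lambda=0$, with $pu$ in place of $u$, and with $s=1/p$. We obtain $f_1\in A^2(pu)$ with
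$$\int|f-f_1|^2\,dV\le\frac{p-1}p\int|f|^2e^{-u}\,dV,$$
which is essentially Guan's sharp effective estimate \cite{Gu19}. Ideals of the local ring at $0$ are closed under locally uniform convergence on the ball. Letting $p\to1$, we see that the germ of $f$ lies in the union of the multiplier ideals of the functions $pu$, $p>1$. So $|f|^2e^{-pu}$ is integrable near $0$ for some $p>1$.

\section{Multipliers of sub-Bergman spaces}

Let $\HD$ and $\HE$ be separable Hilbert spaces. By a Schur function we mean a holomorphic function $\Phi$ on $\Omega$ whose values are contractions from $\HD$ to $\HE$. Multiplication by $\Phi$ is a contraction $T_\Phi$ from $A^2(\lambda)\otimes\HD$ to $A^2(\lambda)\otimes\HE$, and the sub-Bergman space $H(\Phi)=H(T_\Phi)$ has the kernel
$$\bigl(I-\Phi(z)\Phi(w)^*\bigr)K_\lambda(z,w).$$

If $\varphi\not\equiv0$ is a scalar Schur function, then multiplication by $\varphi$ is a unitary operator from $A^2(\lambda)$ onto $A^2(\lambda+\log|\varphi|^2)$, because a locally square integrable meromorphic function is holomorphic. So (\ref{eq3}) is a special case of Theorem~\ref{convex}. For operator-valued symbols we go back to Theorem~\ref{toeplitz}.

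\begin{theorem}\label{two}
For any two Schur functions $\Phi$ and $\Psi$ on $\Omega$ we have
$$\Bigl[\bigl(I-\Phi(z)\Phi(w)^*\bigr)\otimes\bigl(I-\Psi(z)\Psi(w)^*\bigr)\Bigr]K_\lambda(z,w)\succeq0.$$
\end{theorem}

\begin{proof}
First suppose that $\Phi$ and $\Psi$ are finite square matrices with supremum norms less than $1$. The holomorphic function $F=(I-\Phi)^{-1}-\frac12I$ is bounded and satisfies
\begin{equation}\label{eq9}
\bigl(I-\Phi(z)\bigr)\bigl(F(z)+F(w)^*\bigr)\bigl(I-\Phi(w)^*\bigr)=I-\Phi(z)\Phi(w)^*.
\end{equation}
Define $G$ from $\Psi$ in the same way. Then $X=F+F^*$ and $Y=G+G^*$ are admissible. The multiplication operators $A=T_{F\otimes I}$ and $B=T_{I\otimes G}$ commute, and
\begin{gather*}
T_{X\otimes I}=A+A^*,\qquad T_{I\otimes Y}=B+B^*,\\
T_{X\otimes Y}=AB+A^*B+B^*A+A^*B^*.
\end{gather*}
When we substitute these expressions in Theorem~\ref{toeplitz}, the terms $A^*B$ and $B^*A$ cancel, and we are left with
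$$AB+AB^*+BA^*+A^*B^*\ge0.$$
All adjoints now stand on the right. Testing this inequality on sums of kernel functions and using (\ref{eq4}), we get
$$\Bigl[\bigl(F(z)+F(w)^*\bigr)\otimes\bigl(G(z)+G(w)^*\bigr)\Bigr]K_\lambda(z,w)\succeq0.$$
Multiply on the left by $(I-\Phi(z))\otimes(I-\Psi(z))$, and on the right by the adjoint of the same function at $w$. By (\ref{eq9}), this gives the desired result.

A finite rectangular matrix can be made square by adding zero rows or columns, and the original kernel is then a compression of the new one. In the general case it is enough to test positivity on vectors from $\HE_0\otimes\HE_0'$, where $\HE_0$ and $\HE_0'$ are finite-dimensional subspaces of the target spaces of $\Phi$ and $\Psi$. Replace $\Phi$ by $rP_{\HE_0}\Phi|_{\HD_0}$, where $r<1$ and $\HD_0\subset\HD$ is finite-dimensional, and do the same for $\Psi$. We finish the proof by letting $r\to1$ and letting the finite-dimensional subspaces exhaust the two domain spaces.
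\end{proof}

\begin{cor}\label{mult}
Let $\varphi:\Omega\to\D$ be holomorphic.
\begin{itemize}
\item[(a)] The function $\varphi$ is a contractive multiplier of $H(\Phi)$ for every Schur function $\Phi$.
\item[(b)] The operator $T=T_\varphi$ satisfies $I-2TT^*+T^2T^{*2}\ge0$. It is unitarily equivalent to the compression of the shift on $A^2(\D)\otimes\HG$ to a co-invariant subspace, for some Hilbert space $\HG$.
\item[(c)] Suppose $\varphi(a)=0$ and $K_\lambda(a,a)>0$, and let $k_a$ be the normalized kernel of $A^2(\lambda)$ at $a$. Then
$$\intO|G\circ\varphi|^2\,|k_a|^2\,dV_\lambda\le\|G\|^2_{A^2(\D)},\qquad G\in A^2(\D).$$
\end{itemize}
\end{cor}

\begin{proof}
Part (a) is Theorem~\ref{two} with $\Psi=\varphi$. For the other parts consider the positive definite kernel
$$L(z,w)=\bigl(1-\varphi(z)\overline{\varphi(w)}\bigr)^2K_\lambda(z,w).$$
By (\ref{eq4}), its positivity is the inequality in (b). Write $L(z,w)=\langle\gamma(w),\gamma(z)\rangle_\HG$. The map
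$$K_\lambda(\cdot,w)\mapsto\frac{\gamma(w)}{(1-\zeta\overline{\varphi(w)})^2}$$
extends to an isometry from $A^2(\lambda)$ into $A^2(\D)\otimes\HG$ that intertwines $T^*$ with the adjoint of the shift. This proves (b); the construction is Agler's model \cite{Ag85}.

In (c) we have $L(z,a)=K_\lambda(z,a)$, so
$$L(z,w)\succeq\frac{L(z,a)L(a,w)}{L(a,a)}=k_a(z)\overline{k_a(w)}.$$
Therefore,
$$K_\lambda(z,w)\succeq\frac{k_a(z)\overline{k_a(w)}}{(1-\varphi(z)\overline{\varphi(w)})^2}.$$
The function $k_a\,(G\circ\varphi)$ belongs to the space with the kernel on the right, where its norm is at most $\|G\|_{A^2(\D)}$.
\end{proof}

Part (c) extends Littlewood's subordination theorem for the Bergman space to every pseudoconvex domain. If $T$ is bounded below, we can multiply the inequality in (b) by $(T^*T)^{-1}T^*$ on the left and by the adjoint of this operator on the right. The result is
$$TT^*+(T^*T)^{-1}\ge2I.$$
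The opposite inequality holds for $\varphi(z)=z$ on the disk when the logarithm of the weight is subharmonic, that is, when the curvature has the opposite sign. It plays a central role in the work of Hedenmalm, Jakobsson, and Shimorin \cite{HJS02, Sh01}.

\section{Complete Nevanlinna-Pick kernels}

Following \cite{AM02}, we say that $L$ is a CNP kernel on $\Omega$ if
\begin{equation}\label{eq10}
L(z,w)=\frac{\delta(z)\overline{\delta(w)}}{1-b(z)b(w)^*},
\end{equation}
where $\delta$ has no zeros and $b(z)$ is a row vector of norm less than $1$. For such a kernel and any $a\in\Omega$ we have
$$1-\frac{L(z,a)L(a,w)}{L(z,w)L(a,a)}\succeq0;$$
see \cite{AM02}. If $L$ is holomorphic in $z$, then by factoring this last kernel we can arrange in (\ref{eq10}) that $\delta$ and $b$ are holomorphic and $b(a)=0$.

We will also use two classical facts; see \cite[Section VI]{Ca67}. Relatively closed polar sets in the plane are removable for square integrable holomorphic functions, and the complement of a compact non-polar set has a nonzero Bergman space.

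\begin{theorem}\label{cnp}
Suppose $\Omega$ is bounded and $\varphi:\Omega\to\D$ is holomorphic. Then the following are equivalent.
\begin{itemize}
\item[(a)] The kernel $(1-\varphi(z)\overline{\varphi(w)})K_\lambda(z,w)$ of $H(\varphi)$ is a CNP kernel.
\item[(b)] We have $n=1$, the function $\varphi$ maps $\Omega$ conformally onto $\D\setminus F$ for a relatively closed polar set $F$, and $\lambda=\log|g|^2$ for a zero-free holomorphic function $g$.
\end{itemize}
\end{theorem}

\begin{proof}
If (b) holds, then the removability of $F$ gives
\begin{equation}\label{eq11}
K_\lambda(z,w)=\frac{\delta(z)\overline{\delta(w)}}{(1-\varphi(z)\overline{\varphi(w)})^2}
\end{equation}
with $\delta=g\varphi'/\sqrt\pi$, and (a) follows.

Now assume (a) and fix $a\in\Omega$. Composing $\varphi$ with an automorphism of $\D$ affects neither condition, so we may assume that $\varphi(a)=0$. Then
$$K_\lambda(z,w)=\frac{\delta(z)\overline{\delta(w)}}{(1-\varphi(z)\overline{\varphi(w)})(1-b(z)b(w)^*)},$$
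where $b$ is a Schur function with $b(a)=0$. Put
$$Q(z,w)=\frac{1-\varphi(z)\overline{\varphi(w)}}{1-b(z)b(w)^*}.$$
Theorem~\ref{two} with $\Phi=\Psi=\varphi$ shows that $Q\succeq0$, and with $\Phi=\Psi=b$ it shows that $1/Q\succeq0$. Since $Q(z,a)=1$ for all $z$, the Cauchy-Schwarz inequality gives $Q(z,z)\ge1$ and $1/Q(z,z)\ge1$. Thus $Q=1$ on the diagonal, and hence everywhere. This proves (\ref{eq11}).

It follows that $A^2(\lambda)$ consists of the functions $\delta\,(G\circ\varphi)$ with $G\in A^2(\D)$. As $\Omega$ is bounded, this space contains $z_j\delta$ for each $j$, so every coordinate is a function of $\varphi$. Hence $\varphi$ is injective, which forces $n=1$, and the map $G\mapsto\delta\,(G\circ\varphi)$ is unitary.

Applying this map to monomials, we see that the image of the measure $|\delta|^2\,dV_\lambda$ under $\varphi$ has the same moments as normalized area measure on $\D$. The two measures are therefore equal. Thus $F=\D\setminus\varphi(\Omega)$ has area zero, and $\lambda=\log|g|^2$ almost everywhere, where $g=\sqrt\pi\,\delta/\varphi'$. Both sides are subharmonic, so the equality holds everywhere.

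A change of variables now shows that $G\mapsto\delta\,(G\circ\varphi)$ also maps the Bergman space of $\D\setminus F$ into $A^2(\lambda)$. So every function in that space extends holomorphically to $\D$. If $F$ had a compact non-polar subset $F_0$, then a nonzero function in the Bergman space of $\C\setminus F_0$ would extend to a square integrable entire function, which is impossible. Hence $F$ is polar.
\end{proof}

For the unweighted disk we recover the theorem of Luo and Zhu \cite{LZ} that $\varphi$ must be a M\"{o}bius map. For $A^2_\alpha$ with $\alpha>0$ the function $\lambda$ is not harmonic, so no symbol gives a CNP kernel. This case is left open in the arXiv version of \cite{LZ}. We believe that it has since been settled by an argument of M.~Hartz, and we claim no priority for it.

\section{The ranges of the defect operators}

In this section $\Phi=(\varphi_1,\varphi_2,\dots)$ is a holomorphic map from $\Omega$ into the open unit ball of $l^2$, regarded as a row. We write
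$$\rho=1-|\Phi|^2,\qquad E_\Phi=I-\sum_lT_{\varphi_l}T_{\varphi_l}^*,\qquad E_{\overline\Phi}=I-\sum_lT_{\varphi_l}^*T_{\varphi_l}=T_\rho.$$
The function $\rho$ is admissible. The space $H(\Phi)$ is the range of $E_\Phi^{1/2}$, and we let $H(\overline\Phi)$ be the range of $E_{\overline\Phi}^{1/2}$. For a scalar symbol this agrees with our earlier notation. Since $T_{\varphi_l}^*f=P(\overline\varphi_lf)$, we have
\begin{equation}\label{eq12}
\langle E_\Phi f,f\rangle=\langle E_{\overline\Phi}f,f\rangle+\sum_l\|(I-P)(\overline\varphi_lf)\|^2,
\end{equation}
so $E_{\overline\Phi}\le E_\Phi$. We begin with scalar symbols. On the unweighted disk, the equality $H(\varphi)=H(\overline\varphi)$ is proved in \cite{Chu18} with the constant $\sqrt2$, and the first identity below is in \cite{Zhu96, Chu18}.

\begin{theorem}\label{ranges}
Let $\varphi:\Omega\to\D$ be holomorphic and $\rho=1-|\varphi|^2$. Then
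$$H(\varphi)=H(\overline\varphi)=P\bigl(\rho^{1/2}L^2(\lambda)\bigr),$$
and every $f$ in this space satisfies
\begin{equation}\label{eq13}
\|f\|^2_{H(\varphi)}\le\|f\|^2_{H(\overline\varphi)}\le\|f\|^2_{H(\varphi)}+\|f\|^2.
\end{equation}
Moreover,
$$E_\varphi\bigl(A^2(\lambda)\bigr)=E_{\overline\varphi}\bigl(A^2(\lambda)\bigr)=P\bigl(\rho L^2(\lambda)\bigr).$$
\end{theorem}

\begin{proof}
By (\ref{eq12}), $H(\overline\varphi)$ is contractively contained in $H(\varphi)$. According to \cite[I-8]{Sa94}, applied to the contraction $T_\varphi^*$, a function $f\in A^2(\lambda)$ belongs to $H(\overline\varphi)$ if and only if $\varphi f\in H(\varphi)$, and in that case
$$\|f\|^2_{H(\overline\varphi)}=\|f\|^2+\|\varphi f\|^2_{H(\varphi)}.$$
Together with Corollary~\ref{mult}(a), this proves $H(\varphi)=H(\overline\varphi)$ and (\ref{eq13}).

If $E$ is a positive operator and $H$ is the range space of $E^{1/2}$, then $E$ is the adjoint of the inclusion map of $H$. So the range of $E$ consists of those $f\in H$ for which $|\langle g,f\rangle_H|\le C_f\|g\|$ for all $g\in H$. By (\ref{eq13}) and the Cauchy-Schwarz inequality,
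$$\bigl|\langle g,f\rangle_{H(\overline\varphi)}-\langle g,f\rangle_{H(\varphi)}\bigr|\le\|f\|\,\|g\|.$$
Hence $E_\varphi$ and $E_{\overline\varphi}$ have the same range.

Finally, the operator $Sg=P(\rho^tg)$ from $L^2(\lambda)$ to $A^2(\lambda)$ satisfies $SS^*=T_{\rho^{2t}}$. For $t=1/2$ this equals $E_{\overline\varphi}$. For $t=1$ it lies between $E_{\overline\varphi}^2$ and $2E_{\overline\varphi}^2$, by (\ref{eq8}). The remaining assertions now follow from Douglas's range inclusion lemma.
\end{proof}

For $\varphi(z)=z$ on the unweighted disk, the second inequality in (\ref{eq13}) is an equality for every $f$. For a finite Blaschke product acting on $A^2_\alpha$ with $\alpha\ge0$, the two spaces in Theorem~\ref{ranges} are the spaces $A^2_{\alpha-1}$ and $A^2_{\alpha-2}$ of \cite{LZ}.

To treat rows we need one more estimate. It is of Donnelly-Fefferman type, and its proof uses the change of weight of Berndtsson and Charpentier \cite{BC00}.

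\begin{lemma}\label{hardy}
Let $y$ be an admissible scalar function with $\inf y>0$, and put $\omega(\xi)=-\sum_{j,k}y_{j\overline k}\,\xi_j\overline\xi_k$. Let $\sigma\in L^2(\lambda)$ be smooth, and let $q\ge0$ be a measurable function with $|\sum_j\sigma_{\overline j}\,\overline\xi_j|^2\le q\,\omega(\xi)$ for all $\xi\in\C^n$. Then
$$\|(I-P)\sigma\|^2\le\intO yq\,dV_\lambda.$$
\end{lemma}

\begin{proof}
Let $\tau=\sigma-P_y\sigma$ and $h=y^2$. Then $P(y\tau)=0$, which means that $P_h(\tau/y)=0$. We have
$$\Theta_h(\xi)=2y\,\omega(\xi)+2\Bigl|\sum_jy_j\xi_j\Bigr|^2,\qquad h\,(\tau/y)_{\overline j}=y\sigma_{\overline j}-\tau y_{\overline j}.$$
By the Cauchy-Schwarz inequality,
$$\Bigl|\sum_jh\,(\tau/y)_{\overline j}\,\overline\xi_j\Bigr|^2\le\frac{yq+|\tau|^2}2\,\Theta_h(\xi).$$
Lemma~\ref{hormander} now gives
$$\|\tau\|^2=\|\tau/y\|_h^2\le\frac12\intO yq\,dV_\lambda+\frac12\|\tau\|^2.$$
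Since $\|(I-P)\sigma\|\le\|\tau\|<\infty$, the lemma follows.
\end{proof}

\begin{theorem}\label{rows}
For every holomorphic map $\Phi$ from $\Omega$ into the open unit ball of $l^2$ we have
$$E_{\overline\Phi}\le E_\Phi\le(n+1)E_{\overline\Phi},$$
and the constant $n+1$ is best possible. Consequently, $H(\Phi)=H(\overline\Phi)$.
\end{theorem}

\begin{proof}
Take $y=\rho+\varepsilon$ in Lemma~\ref{hardy}, so that $\omega(\xi)=|\Phi'(z)\xi|^2$. Let $\Pi(z)$ be the orthogonal projection of $l^2$ onto the range of $\Phi'(z)$, and let $\{e_l\}$ be the standard basis. For $f\in A^2(\lambda)$ and $\sigma=\overline\varphi_lf$ we have
$$\Bigl|\sum_j\sigma_{\overline j}\,\overline\xi_j\Bigr|^2=|f|^2\,|(\Phi'\xi,e_l)|^2\le|f|^2\,|\Pi e_l|^2\,\omega(\xi).$$
The sum $\sum_l|\Pi e_l|^2$ is the rank of $\Pi$, which is at most $n$. Applying the lemma, summing over $l$, and letting $\varepsilon\to0$, we obtain
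$$\sum_l\|(I-P)(\overline\varphi_lf)\|^2\le n\intO\rho|f|^2\,dV_\lambda.$$
By (\ref{eq12}), this proves the inequality. If $\Omega=\B_n$, $\lambda=0$, and $\Phi(z)=z$, then $E_\Phi1=1$ and $E_{\overline\Phi}1=1/(n+1)$, so the constant cannot be improved.
\end{proof}

Theorem~\ref{rows} reduces several questions about $H(\Phi)$ to pointwise ones. For example, if $A^2(\lambda)\ne\{0\}$ and $\Psi$ is a second map into the ball, then
$$H(\Phi)\subset H(\Psi)\quad\Longleftrightarrow\quad\sup_\Omega\frac{1-|\Phi|^2}{1-|\Psi|^2}<\infty.$$
One implication follows by comparing the two kernels on the diagonal, and the other by comparing the two Toeplitz operators. For scalar symbols on the unweighted disk, see \cite[Proposition 2.3]{KMS}.

Similarly, $E_\Phi$ is compact if and only if $E_{\overline\Phi}$ is. Suppose that $\lambda$ is continuous and that the normalized kernels $k_a$ exist and tend weakly to $0$ as $a$ leaves the compact subsets of $\Omega$, as they do for $A^2_\alpha$ on $\B_n$. Then these operators are compact if and only if $\rho$ vanishes at infinity in $\Omega$. Indeed, $\langle E_\Phi k_a,k_a\rangle=\rho(a)$, and a Toeplitz operator whose symbol vanishes at infinity is compact. Thus proper maps into balls take the place of the finite Blaschke products in \cite{LZ}.

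When the weight has some curvature to spare, the sub-Bergman space is itself a weighted Bergman space.

\begin{theorem}\label{explicit}
Suppose $\lambda+\alpha\log\rho$ is plurisubharmonic for some $\alpha>0$. Then
$$H(\Phi)=H(\overline\Phi)=A^2(\lambda+\log\rho),$$
and
$$\frac\alpha{\alpha+1}\intO\frac{|f|^2}\rho\,dV_\lambda\le\|f\|^2_{H(\overline\Phi)}\le\intO\frac{|f|^2}\rho\,dV_\lambda.$$
\end{theorem}

\begin{proof}
Fix $f\in A^2(\lambda)$, and let $y=\rho+\varepsilon$ and $\sigma=f/y$. By (\ref{eq5}),
$$\|\sigma\|_y^2=\intO\frac{|f|^2}y\,dV_\lambda,\qquad\|P_y\sigma\|_y^2=\bigl\langle(E_{\overline\Phi}+\varepsilon I)^{-1}f,f\bigr\rangle.$$
The function $\log(1+\varepsilon/\rho)$ is a convex decreasing function of $\rho$, so it is plurisubharmonic. Hence so is $\mu=\lambda+\alpha\log y$. Let $h=y^{\alpha+1}$, so that $h\,dV_\mu=y\,dV_\lambda$. Then
$$\Theta_h(\xi)\ge(\alpha+1)y^{\alpha-1}\Bigl|\sum_jy_j\xi_j\Bigr|^2,\qquad h\sigma_{\overline j}=-y^{\alpha-1}y_{\overline j}f.$$
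We apply Lemma~\ref{hormander} with $\mu$ in place of $\lambda$ and with $q=y^{\alpha-1}|f|^2/(\alpha+1)$. This gives
$$\|\sigma-P_y\sigma\|_y^2\le\frac1{\alpha+1}\,\|\sigma\|_y^2,$$
and therefore
$$\frac\alpha{\alpha+1}\intO\frac{|f|^2}{\rho+\varepsilon}\,dV_\lambda\le\bigl\langle(E_{\overline\Phi}+\varepsilon I)^{-1}f,f\bigr\rangle\le\intO\frac{|f|^2}{\rho+\varepsilon}\,dV_\lambda.$$
As $\varepsilon\to0$, the middle term increases to $\|f\|^2_{H(\overline\Phi)}$ if $f\in H(\overline\Phi)$, and to $\infty$ otherwise, by the spectral theorem. Together with Theorem~\ref{rows}, this completes the proof.
\end{proof}

On the ball $\B_n$, the Schwarz-Pick lemma says that $\log[\rho(z)/(1-|z|^2)]$ is plurisubharmonic. So for $\alpha>0$ and {\it every} $\Phi$, the sub-Bergman space of $A^2_\alpha$ consists of the holomorphic functions $f$ with
$$\int_{\B_n}|f(z)|^2\,\frac{(1-|z|^2)^\alpha}{1-|\Phi(z)|^2}\,dV(z)<\infty.$$

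We close with three examples which show that (\ref{eq3}) cannot be improved. First, on the unweighted polydisk the kernel $(1-z_1\overline w_1)^tK_0(z,w)$ is not positive definite for any $t>2$, so two factors are the most that one can have in any dimension. Second, the kernel of $A^2_\alpha$ on the disk with $-1<\alpha<0$ violates (\ref{eq3}) for $\varphi(z)=\psi(z)=z$, so the hypothesis on $\lambda$ cannot be dropped. Third, consider the Hartogs figure
$$\Bigl\{|z_1|<1,\ |z_2|<\tfrac12\Bigr\}\cup\Bigl\{\tfrac12<|z_1|<1,\ |z_2|<1\Bigr\}$$
with $\lambda=0$. Its normalized kernel at the origin is constant, and the mean value of $|z_1|^2$ is $61/104$. By the proof of Corollary~\ref{mult}(c), inequality (\ref{eq3}) would force this mean to be at most $1/2$. So pseudoconvexity cannot be dropped either.

\end{document}
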